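\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\tfh}{\tilde{\mathfrak{h}}}
\newcommand{\tF}{\tilde{\mathcal{F}}}
\newcommand{\tH}{\tilde{\mathcal{H}}}
\newcommand{\Hex}{H^{\mathrm{ex}}}
\newcommand{\cHex}{\mathcal{H}^{\mathrm{ex}}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\one}{\mathbf{1}}
\newcommand{\om}{\omega}
\newcommand{\lam}{\lambda}
\newcommand{\e}{\epsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\ots}{\otimes_{\mathrm{s}}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\re}{\operatorname{Re}}

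\begin{document}

\title{A short proof of asymptotic completeness for Rayleigh scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Faupin and Sigal on asymptotic completeness, below the ionization threshold, for a particle system coupled linearly to a massless Bose field. The tools are the Duhamel formula, the Plancherel theorem and the RAGE theorem. The proof does not use a uniform bound on the photon number, smallness of the coupling or Fermi's Golden Rule, so the result holds without these assumptions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the scattering of massless bosons, called photons below, by a particle system whose energy is too low for ionization. One expects the system to settle into a bound state after sending finitely many photons to infinity. Faupin and Sigal \cite[Theorem 1.3]{FS} proved this statement, the asymptotic completeness of Rayleigh scattering, assuming small coupling, Fermi's Golden Rule, and a bound on the expected photon number which is uniform in time. We give a short proof of their theorem which needs none of these three assumptions.

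\medskip

\noindent\textbf{Model.} Let $\cF:=\Gamma(\fh)$ be the bosonic Fock space over $\fh:=L^2(\R^3)$, with vacuum $\Omega$ and number operator $N$. Let $H_p$ be a self-adjoint operator, bounded below, on a separable Hilbert space $\cH_p$. On $\cH:=\cH_p\otimes\cF$ we consider
\begin{equation}\label{H}
H:=H_p+H_f+I(g),\qquad H_f:=\dG(\om),\qquad I(g):=\int\big(g(k)^*\otimes a(k)+g(k)\otimes a^*(k)\big)\,dk,
\end{equation}
where $\om(k)=|k|$ and the $g(k)$ are bounded operators on $\cH_p$. We are given an exponent $\mu>0$, a threshold $\Sigma\le\infty$ and a bounded, positive, injective operator $\eta$ on $\cH_p$, such that
\begin{align}
&\|\eta^{|\alpha|}\partial^\alpha g(k)\|+\|\partial^\alpha g(k)\,\eta^{|\alpha|}\|\lesssim|k|^{\mu-|\alpha|}\xi(k)\quad\text{for }|\alpha|\le2,\label{g-est}\\
&\eta^{-2}f(H)\ \text{is bounded for all } f\in\mathrm{C}_0^\infty((-\infty,\Sigma)),\label{eta-bnd}\\
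&\eta(H_p+i)^{-1}\ \text{is compact on }\cH_p.\label{eta-cpt}
\end{align}
Here $\xi$ is an ultraviolet cut-off, for which the decay $\xi(k)\lesssim\lan k\ran^{-3-\mu}$ suffices. By \eqref{g-est}, $I(g)$ is infinitesimally $H_f$-bounded, so $H$ is self-adjoint on $D(H_p)\cap D(H_f)$ and bounded below.

The main example is the Nelson model, with $H_p=-\Delta+V$ for a Kato potential $V$, $g(k)=|k|^\mu\xi(k)e^{ikx}$ and $\eta=\lan x\ran^{-1}$. There $\Sigma$ is the ionization threshold, and \eqref{eta-bnd} follows from exponential decay \cite{BFS,Gr}. Condition \eqref{eta-cpt} holds in this model, and also for several particles, for other kinetic energies tending to infinity, and for a band dispersion law on $\ell^2(\mathbb Z^3)$. Another example is the spin-boson model, where $\dim\cH_p<\infty$, $\eta=\one$ and $\Sigma=\infty$.

\medskip

\noindent\textbf{Problem.} Let $\fh_0:=D(\om^{-1/2})\subset\fh$, and let $\cF_{\mathrm{fin}}(\fh_0)$ be the span of the vectors $a^*(h_1)\cdots a^*(h_n)\Omega$ with $n\ge0$ and $h_i\in\fh_0$. For an eigenvector $\Phi$ of $H$ we put
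\[
\Phi\ots a^*(h_1)\cdots a^*(h_n)\Omega:=a^*(h_1)\cdots a^*(h_n)\Phi
\]
and extend by linearity. (The Supplement shows that this is well defined.) Write $\psi_t:=e^{-itH}\psi_0$. As in \cite{FS}, \emph{asymptotic completeness} on $\Ran E_{(-\infty,\Sigma)}(H)$ means the following. For each $\psi_0$ in this space and each $\e>0$ there are finitely many eigenvectors $\Phi_j$ of $H$, with eigenvalues $E_j<\Sigma$, and vectors $f_j\in\cF_{\mathrm{fin}}(\fh_0)$, such that
\begin{equation}\label{AC}
\limsup_{t\to\infty}\Big\|\psi_t-\sum_je^{-itE_j}\,\Phi_j\ots e^{-itH_f}f_j\Big\|\le\e.
\end{equation}

This property was first obtained for a harmonically bound particle and its small perturbations \cite{Ar,Sp}, and then for massive or infrared cut-off fields \cite{DG,FGS}. For massless fields, G\'erard \cite{Ger2} analyzed the states with finitely many escaping photons and, given a Mourre estimate, identified their asymptotic vacua with bound states. The proof in \cite{FS}, developed further in \cite{FS2,FS3}, goes through minimal and maximal photon velocity estimates and through local decay, which in turn rests on Mourre theory and the renormalization group. For weakly coupled spin-boson models, De Roeck and Kupiainen \cite{DK} proved the photon number bound by a cluster expansion. De Roeck, Griesemer and Kupiainen \cite{DGK} deduced completeness for these models from that expansion, without Mourre theory.

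Recently Griesemer and Ku{\ss}maul \cite{GK} announced a simplification of the Faupin--Sigal proof, in which the number bound is replaced by a necessary and sufficient condition on the distribution of $N$. We know their work only from the abstract of a talk.

\medskip

\noindent\textbf{Results.} We prove

\begin{theorem}[Asymptotic completeness]\label{thm:ac}
Assume \eqref{g-est} with $\mu>0$, \eqref{eta-bnd} and \eqref{eta-cpt}. Then asymptotic completeness holds on $\Ran E_{(-\infty,\Sigma)}(H)$.
\end{theorem}

\noindent\textbf{Remarks.}

1) This contains \cite[Theorem 1.3]{FS}. Under the assumptions made there, the ground state is the only bound state below $\Sigma$, and the sum in \eqref{AC} reduces to one term.

2) We have spelled out two features of the setting which are tacit in \cite{FS}. First, the weight in \eqref{g-est} is written there only on the left. It commutes with $g(k)$ in all the models of that paper and is used on both sides, for instance in the proof of Lemma C.4. Second, \eqref{eta-cpt} is not displayed there, $\Sigma$ being defined only for the concrete models above. An abstract statement needs some such condition: for $g=0$, $\eta=\one$ and $\Sigma=\infty$, the conclusion fails whenever $H_p$ has continuous spectrum.

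3) We neither use nor prove the uniform number bound, or the velocity estimates \cite[Theorems 1.1 and 1.2]{FS}. Minimal coupling is not treated here.

\medskip

\noindent\textbf{Approach and organization of the paper.} In Section \ref{sec:rep} we add non-interacting photons of negative frequency. Free photons then move along a line at unit speed, and the Fock space factorizes exactly at any point $R$ of this line. We let this cut \emph{travel with the photons}. The free dynamics does not see such a cut, so there are no commutators to be controlled by propagation estimates.

The proof consists of two estimates, both read off from the Duhamel formula for $a(k)\psi_t$. By the first (Section \ref{sec:dec}), the photons beyond the cut decouple for all later times, up to an error $O(R^{-\mu})$. It uses only that an interval of length $L$ holds $O(L)$ photons on average, whatever their total number. By the second (Section \ref{sec:cpt}), the rest of the system eventually stays near a finite-dimensional subspace independent of $R$, because the radiated energy is finite. In Section \ref{sec:pf} the RAGE theorem shows that this rest is bound. Two elementary lemmas are proven in Appendix \ref{sec:app}, and the Supplement recalls the bounds on field operators that we need.

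Several ingredients are borrowed. The translation representation is that of Lax and Phillips \cite{LP}. Negative frequencies were introduced by Jak\v{s}i\'c and Pillet \cite{JP} and applied to massless scattering in \cite{Ger2}. The Fock space partition of unity comes from \cite{DG}. Combining an incoming/outgoing decomposition with the RAGE theorem is the method of Enss \cite{En}. Compactness was derived from the pull-through formula in \cite{Ger1}, for ground states, and compactness of the state reduced to a ball is a step in \cite{DGK}. The principle that local relaxation implies completeness appears in \cite{DGK} and, for quantum Markov chains, in \cite{KM}. To our knowledge, the two estimates, which require no control of the total photon number, are new.

\medskip

\noindent\textbf{Notations.} We set $\lan x\ran:=(1+|x|^2)^{1/2}$, $H_0:=H_p+H_f$, $P_\lam:=E_{(-\infty,\lam]}(H)$ and $\bar P_\lam:=\one-P_\lam$. For $\lam<\Sigma$, the operators $H_pP_\lam$, $H_fP_\lam$ and $\eta^{-2}P_\lam$ are bounded. The constants implicit in $\lesssim$ may depend on the model, the initial state and the energy cut-offs, but not on times or on the lengths $L$, $R$, $\ell$. Identity factors in tensor products are omitted. Lowering $\mu$ if necessary, we assume $0<\mu<1/2$.

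\section{Translation representation}\label{sec:rep}

\subsection{Negative frequencies}
Let $\tfh:=L^2(\R\times S^2,d\om\,d\sigma)$. We identify $\fh$ with the subspace $\{\om>0\}$ of $\tfh$ by $h\mapsto\om h(\om\sigma)$. Then $\tF:=\Gamma(\tfh)=\cF\otimes\cF_-$, where $\cF_-$ is the Fock space over $\{\om<0\}$. We set
\[
\tH:=\cH_p\otimes\tF=\cH\otimes\cF_-,\qquad\tilde H:=H\otimes\one+\one\otimes\dG(\om),
\]
and identify $\cH$ with $\cH\otimes\Omega$, on which $\tilde H=H$. On the orthogonal complement of $\cH$, the spectral measures of $\tilde H$ in product vectors are convolutions with atomless measures. Hence \emph{$\tilde H$ and $H$ have the same eigenvectors}.

For $h\in\tfh$ let $\hat h(r):=(2\pi)^{-1/2}\int e^{i\om r}h(\om,\cdot)\,d\om\in L^2(S^2)$. We write $\one_{r>R}$, etc., for the orthogonal projections which multiply $\hat h$ by the corresponding characteristic functions. The free evolution $e^{-it\om}$ sends $\hat h(r)$ to $\hat h(r-t)$, so
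\begin{equation}\label{shift}
e^{-it\om}\one_{r>R}=\one_{r>R+t}\,e^{-it\om}.
\end{equation}

We regard $g$ as the bounded operator $u\mapsto g(\cdot)u$ from $\cH_p$ to $\fh\otimes\cH_p\subset\tfh\otimes\cH_p$. Then $\hat g(r)$ maps $\cH_p$ to $L^2(S^2;\cH_p)$. Let $m_\ell$ be the average $(m_\ell\hat h)(r):=\ell^{-1}\int_0^\ell\hat h(r+u)\,du$. The next two lemmas are proven in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:g}
For $L\ge1$,
\begin{equation}\label{g-tail}
\|\one_{|r|>L}\,g\eta^2\|+\|\one_{|r|>L}\,\eta^2g\|\lesssim L^{-\frac32-\mu}.
\end{equation}
Moreover,
\begin{equation}\label{g-L1}
\int\|\hat g(r)\eta^2\|\,dr<\infty,\qquad\lim_{\ell\to\infty}\int\|(m_\ell\hat g)(r)\eta^2\|\,dr=0.
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:particle}
Let $T_n$ be bounded operators from $\cH_p$ to a Hilbert space, with $T_n\to0$ strongly. Then $\|T_nP_\lam\|\to0$ for $\lam<\Sigma$.
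\end{lemma}

\subsection{Pull-through formula}
Let $(A\psi)(k):=a(k)\psi$. For $\psi\in D(N^{1/2})$ this is an element of $\fh\otimes\cH\subset\tfh\otimes\cH$, and for a one-photon operator $b$,
\begin{equation}\label{A}
\|bA\psi\|^2=\lan\psi,\dG(b^*b)\psi\ran.
\end{equation}
In particular, $A$ is bounded from $D(H)$ to $L^2(\R^3,\om\,dk;\cH)$. The commutation relation $a(k)H=(H+\om(k))a(k)+g(k)$ gives the Duhamel formula
\begin{equation}\label{Duh}
A\psi_t=e^{-it(H+\om)}A\psi_0-i\int_0^te^{-is(H+\om)}g\,\psi_{t-s}\,ds,\qquad\psi_0\in D(H).
\end{equation}
(To verify it, differentiate $\lan e^{isH}\phi,a(e^{is\om}h)\psi_{t-s}\ran$ in $s$, for $\phi\in D(H)$ and $h\in\mathrm C_0^\infty(\R^3\setminus\{0\})$.) The integral lies in $\fh\otimes\cH$, so the evolution preserves $D(H)\cap D(N^{1/2})$. Writing $f\in\mathrm C_0^\infty(\R)$ as $f(x)=\int\varphi(t)e^{-itx}dt$, with a Schwartz function $\varphi$, we obtain
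\begin{equation}\label{Duh-f}
Af(H)\psi_0=f(H+\om)A\psi_0-i\int dt\,\varphi(t)\int_0^te^{-is(H+\om)}g\,\psi_{t-s}\,ds.
\end{equation}
Thus $f(H)$ also preserves $D(H)\cap D(N^{1/2})$. Another consequence is that the removal of a distant photon hardly raises the energy:

\begin{lemma}\label{lem:energy}
For $\lam<\lam'<\Sigma$ and $L\ge1$, we have $\|\one_{r>L}\bar P_{\lam'}AP_\lam\|\lesssim L^{-\frac32-\mu}$.
\end{lemma}

\begin{proof}
Apply \eqref{Duh-f} to $\psi_0\in\Ran P_\lam$, with $f$ supported in $(-\infty,\lam')$ and $f(H)P_\lam=P_\lam$. Since $\om\ge0$ on $\fh$, the first term is annihilated by $\bar P_{\lam'}$. In the second term use
\[
\|\one_{r>L}e^{-is\om}gP_\lam\|=\|\one_{r>L-s}\,gP_\lam\|\lesssim\lan s\ran^2L^{-\frac32-\mu},
\]
which follows from \eqref{g-tail} if $|s|\le L/2$ and is trivial otherwise.
\end{proof}

The set of $\psi_0$ for which \eqref{AC} can be achieved for every $\e$ is closed. By the observation after \eqref{Duh-f}, it therefore suffices to prove Theorem \ref{thm:ac} for
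\begin{equation}\label{psi0}
\psi_0\in\Ran P_\lam\cap D(N^{1/2}),\qquad\lam<\Sigma,\qquad\|\psi_0\|=1.
\end{equation}
\emph{We fix such a state from now on.} Put $F_t:=e^{it(H+\om)}A\psi_t$. Then \eqref{Duh} reads
\begin{equation}\label{F}
\widehat{A\psi_t}(r)=e^{-itH}\hat F_t(r-t),\qquad\hat F_t(r)=\widehat{A\psi_0}(r)-i\int_0^te^{isH}\hat g(r+s)\psi_s\,ds.
\end{equation}
Since $\|\eta^{-2}\psi_s\|\lesssim1$, the last integral is bounded uniformly in $r$ and $t$ by \eqref{g-L1}. It also converges for $t=\infty$, which defines $\hat F_\infty(r)$. Since $A\psi_0$ is square integrable, we get the bound which takes the place of a bound on $N$:
\begin{equation}\label{density}
\|\one_{L<r\le2L}A\psi_t\|\lesssim L^{1/2},\qquad L\ge1,\ t\ge0.
\end{equation}

\subsection{Partition of unity}
Let $U_R:\tF\to\tF\otimes\tF$ be the isometry defined by $U_R\Omega=\Omega\otimes\Omega$ and
\[
U_R\,a^*(h)=\big(a^*(\one_{r<R}h)\otimes\one+\one\otimes a^*(\one_{r>R}h)\big)U_R.
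\]
It is the usual identification of $\tF$ with $\Gamma(\one_{r<R}\tfh)\otimes\Gamma(\one_{r>R}\tfh)$. We view it as a map from $\tH$ to $\cHex:=\tH\otimes\tF$, and set
\[
\Hex:=\tilde H\otimes\one+\one\otimes\dG(\om).
\]
Operators on $\tH$ act on the first factor of $\cHex$.

\section{The decoupling estimate}\label{sec:dec}

\begin{proposition}\label{prop:dec}
For $R\ge1$ and $t,s\ge0$,
\begin{equation}\label{dec}
\|U_{R+s}\psi_{t+s}-e^{-is\Hex}U_R\psi_t\|\lesssim R^{-\mu}.
\end{equation}
\end{proposition}

The proof rests on the following bound on the interaction with distant photons.

\begin{lemma}\label{lem:far}
For $L\ge1$ and $t\ge0$, we have $\|I(\one_{r>L}g)\psi_t\|\lesssim L^{-1-\mu}$.
\end{lemma}

\begin{proof}
Let $v:=\one_{L<r\le2L}\,g$ and $X:=\one_{L<r\le2L}A\psi_t$. The commutation relations give (see \eqref{CCR})
\begin{equation}\label{Iv}
\|I(v)\psi_t\|\le\|v\psi_t\|+\|v^*X\|+\|vX\|.
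\end{equation}
Fix $\lam'\in(\lam,\Sigma)$ and write $X=P_{\lam'}X+\bar P_{\lam'}X$. By \eqref{density} and Lemma \ref{lem:energy},
\[
\|\eta^{-2}P_{\lam'}X\|\lesssim L^{1/2},\qquad\|\bar P_{\lam'}X\|\lesssim L^{-\frac32-\mu}.
\]
We also have $\|v\|\le\|g\|$ and, by \eqref{g-tail}, $\|v\eta^2\|+\|v^*\eta^2\|\lesssim L^{-\frac32-\mu}$. Hence the right side of \eqref{Iv} is $O(L^{-1-\mu})$. Now replace $L$ by $2^nL$ and sum over $n\ge0$. The series converges to $I(\one_{r>L}g)\psi_t$ by \eqref{CCR}, since $\psi_t\in D(N^{1/2})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dec}]
Let $\tilde H_0$ and $\Hex_0$ denote $\tilde H$ and $\Hex$ with $g=0$. By \eqref{shift}, we have the exact relation $U_{R+s}=e^{-is\Hex_0}U_Re^{is\tilde H_0}$. Hence
\[
W(s):=e^{is\Hex}U_{R+s}\psi_{t+s}=\big(e^{isH}e^{-isH_0}\big)\,U_R\,\big(e^{isH_0}\psi_{t+s}\big).
\]
Tested against vectors in the domain of $H$, this function is continuously differentiable, with
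\[
W'(s)=ie^{is\Hex}\big(I(g)U_{R+s}-U_{R+s}I(g)\big)\psi_{t+s}.
\]
Let $v:=\one_{r>R+s}\,g$. Since $U_{R+s}$ intertwines $I(g-v)$ with itself, we may replace $g$ by $v$ in this formula. The first factor of $U_{R+s}\psi_{t+s}$ has no photons in $\{r>R+s\}$, so \eqref{CCR} gives $\|I(v)U_{R+s}\psi_{t+s}\|\le\|v\psi_{t+s}\|$. By \eqref{g-tail} and Lemma \ref{lem:far},
\[
\|W'(s)\|\le\|v\psi_{t+s}\|+\|I(v)\psi_{t+s}\|\lesssim(R+s)^{-1-\mu}.
\]
Integration in $s$ gives \eqref{dec}, because $\mu>0$.
\end{proof}

\section{The compactness estimate}\label{sec:cpt}

\begin{proposition}\label{prop:cpt}
For every $\e>0$ there is a finite rank orthogonal projection $K$ on $\tH$ such that, for all sufficiently large $R$,
\begin{equation}\label{cpt}
\limsup_{t\to\infty}\|(\one-K)U_R\psi_t\|\le\e.
\end{equation}
\end{proposition}

We first show that the outgoing radiation dies out.

\begin{lemma}\label{lem:flux}
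For every $R>0$, we have $\int_0^R\|\hat F_\infty(r-t)\|^2\,dr\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
The average $m_\ell$ multiplies by $\ell^{-1}\int_0^\ell e^{iu\om}du$, which differs from $1$ by at most $\min(2,\ell|\om|/2)\le(\ell|\om|)^{1/2}$. Therefore
\[
\|(1-m_\ell)\hat F_t\|_{L^2}\le\ell^{1/2}\|\om^{1/2}F_t\|=\ell^{1/2}\|H_f^{1/2}\psi_t\|\lesssim\ell^{1/2}.
\]
Since $\hat F_t-\hat F_\infty\to0$ locally uniformly, Fatou's lemma gives $(1-m_\ell)\hat F_\infty\in L^2$. By \eqref{F},
\[
\hat F_\infty(r)=\Big[(1-m_\ell)\hat F_\infty+m_\ell\widehat{A\psi_0}\Big](r)-i\int_0^\infty e^{isH}(m_\ell\hat g)(r+s)\psi_s\,ds.
\]
The function in brackets is square integrable, so its $L^2$ norm on $[-t,R-t]$ tends to zero. By \eqref{g-L1}, the last term tends to zero uniformly in $r$ as $\ell\to\infty$. Let $t\to\infty$, and then $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cpt}]
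We express the photons in $\{r<0\}$ through the past of the evolution, and those in $\{0<r<R\}$ through its future. Since $\|\one_{r<0}e^{-it\om}A\psi_0\|\to0$, formula \eqref{Duh} gives
\[
\one_{r<0}A\psi_t=-i\int_0^te^{-isH}\,\one_{r<0}\,e^{-is\om}g\,\psi_{t-s}\,ds+o(1),\qquad t\to\infty.
\]
Next, write $\int_0^t=\int_0^\infty-\int_t^\infty$ in \eqref{F}. Lemma \ref{lem:flux} gives, for fixed $R$,
\[
\one_{0<r<R}A\psi_t=i\int_0^\infty e^{isH}\,\one_{0<r<R}\,e^{is\om}g\,\psi_{t+s}\,ds+o(1),\qquad t\to\infty.
\]
By \eqref{shift} and \eqref{g-tail}, replacing $\one_{0<r<R}$ by $\one_{r>0}$ in the last integral changes it by $O(R^{-1/2})$. Thus, for any orthogonal projection $b$ on $\tfh$,
\begin{equation}\label{cb}
\limsup_{t\to\infty}\|b\one_{r<R}A\psi_t\|\le c(b)+O(R^{-1/2}),\qquad c(b):=\sum_\pm\int_0^\infty\|b\,\one_{\pm r>0}\,e^{\pm is\om}gP_\lam\|\,ds.
\end{equation}
The integrands are bounded by $\|\one_{|r|>s}\,gP_\lam\|\lesssim\lan s\ran^{-3/2}$, so $c(\one)<\infty$.

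Let $\Pi_n$ and $\pi_n$ be finite rank orthogonal projections on $\cH_p$ and $\tfh$, respectively, which converge strongly to $\one$. By Lemma \ref{lem:particle} and dominated convergence, $\|(\one-\Pi_n)P_\lam\|\to0$ and $c(\one-\pi_n)\to0$. The projection $K_n:=\Pi_n\otimes\Gamma(\pi_n)\one_{N\le n}$ has finite rank. It is a product of three commuting projections, whence
\[
\one-K_n\le(\one-\Pi_n)+\dG(\one-\pi_n)+N/n.
\]
By \eqref{A}, the expectation of $\dG(b)$ in $U_R\psi_t$ equals $\|b\one_{r<R}A\psi_t\|^2$. So \eqref{cb} yields
\[
\limsup_{t\to\infty}\|(\one-K_n)U_R\psi_t\|\le\|(\one-\Pi_n)P_\lam\|+c(\one-\pi_n)+n^{-1/2}c(\one)+O(R^{-1/2}).
\]
Take $K=K_n$ with $n$ large.
\end{proof}

\noindent\textbf{Remark.} If one keeps the hypothesis $\sup_t\|N^{1/2}\psi_t\|<\infty$ of \cite{FS}, the argument is shorter still. Lemma \ref{lem:far} then needs no dyadic sum, and Lemma \ref{lem:flux} is immediate because $\hat F_\infty\in L^2$ by Fatou's lemma.

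\section{Proof of Theorem \ref{thm:ac}}\label{sec:pf}

\subsection{Relaxation to bound states}
Let $Q$ be the projection onto the continuous spectral subspace of $\tilde H$. We use the RAGE theorem in the following form \cite[Theorem 5.8]{CFKS}: for every compact operator $K$,
\begin{equation}\label{RAGE}
\lim_{T\to\infty}\Big\|\frac1T\int_0^Te^{is\tilde H}QKQe^{-is\tilde H}\,ds\Big\|=0.
\end{equation}

\begin{lemma}\label{lem:relax}
$\lim_{R\to\infty}\limsup_{t\to\infty}\|QU_R\psi_t\|=0$.
\end{lemma}

\begin{proof}
Let $\e>0$ and take $K$ from Proposition \ref{prop:cpt}. The integrand in \eqref{RAGE} is norm continuous, so we may pass to a Riemann sum. This gives times $s_1,\dots,s_m\ge0$ such that
\[
\frac1m\sum_{l=1}^m\|Ke^{-is_l\Hex}Q\Psi\|^2=\frac1m\sum_{l=1}^m\|Ke^{-is_l\tilde H}Q\Psi\|^2\le\e^2
\]
for all unit vectors $\Psi\in\cHex$. For $\Psi=U_R\psi_t$ and $s\ge0$, Proposition \ref{prop:dec} gives
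\begin{align*}
\|Q\Psi\|^2&=\lan e^{-is\Hex}Q\Psi,\,U_{R+s}\psi_{t+s}\ran+O(R^{-\mu})\\
&\le\|Ke^{-is\Hex}Q\Psi\|+\|(\one-K)U_{R+s}\psi_{t+s}\|+O(R^{-\mu}).
\end{align*}
Averaging over $s=s_1,\dots,s_m$ and using \eqref{cpt}, we find $\limsup_{t\to\infty}\|QU_R\psi_t\|^2\le2\e+O(R^{-\mu})$ for large $R$.
\end{proof}

\subsection{Scattering map}
Fix $R\ge1$. We return to the physical space by means of the contractions
\[
S_t:=\Gamma(\one_{\om>0})\,U_{R+t}^*\,e^{-it\Hex}:\ \cHex\to\cH.
\]
Call $f=a^*(h_1)\cdots a^*(h_n)\Omega\in\tF$ \emph{admissible} if each $\hat h_i$ has compact support in $(R,\infty)$ and $\int\hat h_i(r)\,dr=0$. Such $h_i$ are dense in $\one_{r>R}\tfh$, so the admissible vectors span a dense subspace of $\Gamma(\one_{r>R}\tfh)$. Since $\|h_i(\om,\cdot)\|\lesssim|\om|$, we have $h_i^+:=\one_{\om>0}h_i\in\fh_0$. We put $f^+:=a^*(h_1^+)\cdots a^*(h_n^+)\Omega\in\cF_{\mathrm{fin}}(\fh_0)$.

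\begin{lemma}\label{lem:S}
Let $H\Phi=E\Phi$ and let $f$ be admissible. Then, as $t\to\infty$,
\begin{equation}\label{S}
S_t(\Phi\otimes f)=e^{-itE}\,\Phi\ots e^{-itH_f}f^++o(1).
\end{equation}
If $E\ge\Sigma$, then $P_\nu S_t(\Phi\otimes f)\to0$ for every $\nu<\Sigma$.
\end{lemma}

\begin{proof}
Write $h_{i,t}:=e^{-it\om}h_i\in\one_{r>R+t}\tfh$, and for $u\in\cH$ put
\[
C_tu:=a^*(h_{1,t}^+)\cdots a^*(h_{n,t}^+)u,\qquad Y_tu:=\Gamma(\one_{\om>0})U_{R+t}^*\big(u\otimes e^{-it\dG(\om)}f\big).
\]
Then \eqref{S} says that $(Y_t-C_t)\Phi\to0$. If $u$ has finitely many photons, the definition of $U_{R+t}$ gives
\[
Y_tu=C_t\,\Gamma(\one_{\om>0}\one_{r<R+t})u=C_tu+o(1).
\]
Let $M$ be as in the Supplement. The operators $Y_t$ and, by \eqref{M}, $C_tM^{-n/2}$ are bounded uniformly in $t$. As $\Phi\in D(M^{n/2})$, we have $\one_{N\le m}\Phi\to\Phi$ in the graph norm of $M^{n/2}$. This proves \eqref{S}.

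Now let $E\ge\Sigma$. We show by induction on $n$ that $P_\nu C_t\Phi\to0$ for all $\nu<\Sigma$. The case $n=0$ is clear. For $n\ge1$ write $C_t\Phi=a^*(h_{1,t}^+)Z_t$, where $Z_t$ is bounded in $t$, and let $\nu<\nu'<\Sigma$. Then
\[
\|P_\nu C_t\Phi\|\le\|a(h_{1,t}^+)P_\nu\|\,\|P_{\nu'}Z_t\|+\|\bar P_{\nu'}a(h_{1,t}^+)P_\nu\|\,\|Z_t\|.
\]
The first term tends to zero by \eqref{M} and the induction hypothesis. Since $\bar P_{\nu'}AP_\nu$ takes values in $\fh\otimes\cH$, pairing it with $h_{1,t}^+$ is the same as pairing it with $h_{1,t}$. So the second term is at most $\|h_1\|\,\|\one_{r>R+t}\bar P_{\nu'}AP_\nu\|\,\|Z_t\|$, which tends to zero by Lemma \ref{lem:energy}.
\end{proof}

\subsection{Asymptotic completeness}
Let $\psi_0$ be as in \eqref{psi0} and let $0<\e<1$. By Proposition \ref{prop:dec} and Lemma \ref{lem:relax}, we can fix $R$ and $t_0$ such that the left side of \eqref{dec} is at most $\e$ for all $t,s\ge0$, and $\|QU_R\psi_{t_0}\|<\e$.

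The vector $(\one-Q)U_R\psi_{t_0}$ lies in $\cH_{\mathrm{pp}}\otimes\Gamma(\one_{r>R}\tfh)$, where $\cH_{\mathrm{pp}}$ is the closed span of the eigenvectors of $H$. Hence there is a finite sum $\Theta=\sum_j\Phi_j\otimes f_j$, with $H\Phi_j=E_j\Phi_j$ and $f_j$ admissible, such that $\|U_R\psi_{t_0}-\Theta\|\le\e$. By \eqref{dec},
\[
\|\psi_{t_0+t}-S_t\Theta\|\le2\e\qquad\text{for all }t\ge0.
\]

It remains to discard the terms with $E_j\ge\Sigma$. Let $\Theta'$ be the sum of the terms with $E_j<\Sigma$. By orthogonality, $\|S_t\Theta'\|\le\|\Theta\|\le1+\e$. Since $\psi_{t_0+t}\in\Ran P_\lam$, the second part of Lemma \ref{lem:S} gives
\[
\re\lan\psi_{t_0+t},S_t\Theta'\ran=\re\lan\psi_{t_0+t},S_t\Theta\ran+o(1)\ge1-2\e+o(1).
\]
Consequently,
\[
\limsup_{t\to\infty}\|\psi_{t_0+t}-S_t\Theta'\|^2\le1+(1+\e)^2-2(1-2\e)\le7\e.
\]
In view of \eqref{S}, this is \eqref{AC}, with the photon states $e^{it_0(E_j+H_f)}f_j^+$ and with $\sqrt{7\e}$ in place of $\e$. Theorem \ref{thm:ac} is proven. \qed

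\appendix

\section{Two elementary lemmas}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:g}]
Let $G(\om):\cH_p\to L^2(S^2;\cH_p)$ represent $g\eta^2$ or $\eta^2g$. Then $G(\om)=0$ for $\om\le0$ and, by \eqref{g-est},
\begin{equation}\label{G}
\|G^{(j)}(\om)\|\lesssim\om^{1+\mu-j}\lan\om\ran^{-3-\mu},\qquad\om>0,\quad j=0,1,2.
\end{equation}
Take a smooth function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set $G_1(\om):=\chi(L\om)G(\om)$ and $G_2:=G-G_1$. Since $\mu<1/2$,
\[
\int\|G_1\|^2d\om\lesssim L^{-3-2\mu},\qquad\int\|G_2''\|^2d\om\lesssim\int_{1/L}^\infty\om^{2\mu-2}d\om\lesssim L^{1-2\mu}.
\]
For a unit vector $u\in\cH_p$, the Plancherel theorem gives $\|\one_{|r|>L}Gu\|\le\|G_1u\|+L^{-2}\|G_2''u\|\lesssim L^{-\frac32-\mu}$. This is \eqref{g-tail}.

Since $\mu>0$, \eqref{G} shows that $G$ and $G'$ vanish at $0$ and that $G$, $G'$, $G''$ are integrable. Hence $\|\hat G(r)\|\lesssim\lan r\ran^{-2}$ and $\int\hat G(r)\,dr=\sqrt{2\pi}\,G(0)=0$. With $\phi_\ell:=\ell^{-1}\one_{[-\ell,0]}$, we can therefore write $(m_\ell\hat G)(r)=\int(\phi_\ell(r-r')-\phi_\ell(r))\hat G(r')\,dr'$, and
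\[
\int\|(m_\ell\hat G)(r)\|\,dr\le2\int\min(1,|r'|/\ell)\,\|\hat G(r')\|\,dr'\to0\qquad\text{as }\ell\to\infty.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:particle}]
For $\delta>0$, the operator $B_\delta:=\one_{\eta\ge\delta}\one_{H_p\le1/\delta}$ is compact on $\cH_p$ by \eqref{eta-cpt}. So $\|T_nB_\delta\|\to0$ as $n\to\infty$. The $T_n$ are uniformly bounded, and $\|(\one-B_\delta)P_\lam\|\le\delta^2\|\eta^{-2}P_\lam\|+\delta\|H_pP_\lam\|$. Let $n\to\infty$, and then $\delta\to0$.
\end{proof}

\section*{Supplement. Creation and annihilation operators}

\setcounter{equation}{0}
\renewcommand{\theequation}{S.\arabic{equation}}

For a bounded operator $v:\cH_p\to\tfh\otimes\cH_p$, define $a(v):=v^*A$ on $D(N^{1/2})\subset\tH$. Let $a^*(v)$ be its adjoint and $I(v):=a(v)+a^*(v)$. For $v=g$ this agrees with \eqref{H}. In kernel notation, with $x,y$ ranging over the variables $(r,\sigma)$, the canonical commutation relations give
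\[
\|a^*(v)\psi\|^2=\|v\psi\|^2+\iint\lan v(x)a(y)\psi,\,v(y)a(x)\psi\ran\,dx\,dy.
\]
If $v=\one_{r\in J}\,v$ for an interval $J$, only points with $r\in J$ contribute. The Cauchy--Schwarz inequality then yields
\begin{equation}\label{CCR}
\|I(v)\psi\|\le\|v\psi\|+\|v^*X\|+\|vX\|,\qquad X:=\one_{r\in J}A\psi.
\end{equation}
Here $v^*X\in\tH$, while $vX\in\tfh\otimes\tfh\otimes\tH$ is obtained by letting $v$ act on the particle variables of $X$.

On $\cH$, let $M:=\one+\dG(\min(\om,1))$ and $\|v\|_\om^2:=\int(1+|k|^{-1})\|v(k)\|^2dk$. Let $a^\#$ stand for $a$ or $a^*$. For $m\ge0$,
\begin{equation}\label{M}
\|M^ma^\#(v)\psi\|\le C_m\|v\|_\om\|M^{m+\frac12}\psi\|.
\end{equation}
For $m=0$ this is the standard bound, obtained from the Cauchy--Schwarz inequality as above. The general case follows by decomposing $\psi$ along the spectral intervals $l\le M<l+1$, since one photon changes $M$ by at most $1$.

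Finally, if $H\Phi=E\Phi$, then $\Phi\in D(M)$ and $\Phi=(H_0+i)^{-1}(E+i-I(g))\Phi$. The resolvent commutes with $M$ and maps $D(M^m)$ into $D(M^{m+1})$. By \eqref{M}, $\Phi\in D(M^{m+\frac12})$ thus implies $\Phi\in D(M^{m+1})$. So every eigenvector belongs to $D(M^m)$ for all $m$, and $\Phi\ots f$ is well defined for $f\in\cF_{\mathrm{fin}}(\fh_0)$.

\end{document}
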